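\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fol}{\text{\upshape F\o l}}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Amenable groups and polynomial isoperimetric inequalities in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated group of finite cohomological dimension. Assume that its Dehn functions are polynomially bounded in every degree, or that its asymptotic cones are contractible. We prove that a finitely generated subgroup of $\Gamma$ is virtually nilpotent unless its F\o lner function exceeds every iterated exponential. In particular, Grigorchuk's Gap Conjecture holds for these subgroups, with any exponent less than $1$. The main tool is a probability measure $\rho_B$, attached to each finite set $B\subset\Gamma$ by means of Radon's theorem.
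\end{abstract}

\section{Introduction}

Non-positive curvature leaves little room for amenability: an amenable subgroup of a $\mathrm{CAT}(0)$ group is virtually abelian \cite{AB}. It is natural to ask how much of this survives if one keeps only the coarse consequences of non-positive curvature, namely polynomial isoperimetric inequalities or contractible asymptotic cones. Nilpotent groups have both properties, so the best possible conclusion is that finitely generated amenable subgroups are virtually nilpotent. The classical Dehn function is not enough for this, since it is quadratic for some polycyclic groups of exponential growth \cite{Dr}. We show that filling in \emph{all} degrees comes very close to being enough, provided the ambient group is finite-dimensional.

Let $H$ be a group with a finite symmetric generating set $S$, and let $B_r$ be the ball of radius $r$ about the identity. For a nonempty finite set $F\subset H$ and for $t>0$, put
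$$\eps(F)=\frac{1}{|F|}\sum_{s\in S}|sF\mathbin{\triangle}F|,\qquad \Fol(t)=\inf\{|F| : \eps(F)\le 1/t\}.$$
The \textbf{F\o lner function} $\Fol$ is finite everywhere exactly when $H$ is amenable. Define $\tow(0)=1$ and $\tow(j+1)=e^{\tow(j)}$, and let $\log^* r$ be the least $j$ with $\tow(j)\ge r$. We consider two conditions on a finitely generated group $\Gamma$:
\begin{itemize}
\item[(D)] $\Gamma$ is of type $F_\infty$, and each of its Dehn functions $\delta^{(j)}$, $j\ge1$, is bounded by a polynomial;
\item[(C)] every asymptotic cone of $\Gamma$ is contractible.
\end{itemize}
A bounded combing by quasi-geodesics induces a contraction of each asymptotic cone. Thus (C) holds for all quasi-geodesically combable groups, and in particular for semihyperbolic ones.

\begin{thm}\label{thm:main}
Let $d\ge3$ and $K=8d+12$. Let $\Gamma$ be a finitely generated group of cohomological dimension at most $d$ which satisfies {\rm(D)} or {\rm(C)}. If a finitely generated subgroup $H<\Gamma$ is not virtually nilpotent, then there is $t_0>0$ such that its F\o lner function satisfies
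$$\Fol(K^jt_0)\ge\tow(j)\qquad\text{for all }j\ge0.$$
\end{thm}

The subgroup $H$ may be distorted, and need not be finitely presented. Grigorchuk's Gap Conjecture \cite{Gri} predicts that a group whose growth is slower than $e^{\sqrt r}$ is virtually nilpotent. Here we obtain much more.

\begin{cor}\label{cor:growth}
Under the hypotheses of Theorem~\ref{thm:main}, there is $c>0$ such that, for all large $r$,
$$\log|B_r|\ge \frac{c\,r}{K^{\log^* r}}\qquad\text{and}\qquad \mathbb E\,|w_r|\ge\frac{c\,r}{K^{2\log^* r}},$$
where $(w_r)$ is the random walk on $H$ with steps uniform in $S\cup\{1\}$.
\end{cor}

The theorem falls short of a complete answer to the question above: it does not exclude amenable subgroups whose F\o lner function exceeds every iterated exponential. It does give a complete answer in the following situations.

\begin{cor}\label{cor:amenable}
Let $\Gamma$ be as in Theorem~\ref{thm:main} and $H<\Gamma$ be finitely generated and amenable. Then $H$ is virtually nilpotent in each of the following cases:
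\begin{itemize}
\item[(i)] $H$ is elementary amenable;
\item[(ii)] $\Gamma$ has finite asymptotic dimension, with a control function bounded by some iterated exponential.
\end{itemize}
\end{cor}

\begin{cor}\label{cor:EA}
A finitely generated elementary amenable group satisfying {\rm(D)} or {\rm(C)} is virtually nilpotent.
\end{cor}

It is a well-known open question whether a closed Riemannian manifold without conjugate points must be flat if its fundamental group has subexponential growth. Our method gives a partial answer.

\begin{cor}\label{cor:ncp}
Let $M$ be a closed Riemannian manifold without conjugate points. Assume that there are constants $C,a$ such that
$$|J(s)|\le C(1+t)^a\,|J(t)|\qquad(0\le s\le t)$$
for every Jacobi field $J$ along a unit speed geodesic with $J(0)=0$. Then either $M$ is flat, or $H=\pi_1(M)$ satisfies the conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:growth}, with $d=\max\{3,\dim M\}$.
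\end{cor}

The closest earlier results use more structure. The theorem of S.~Adams and W.~Ballmann \cite{AB} relies on convex functions. The theorems on polycyclic subgroups of biautomatic and semihyperbolic groups, due to S.~Gersten and H.~Short \cite{GS} and to J.~Alonso and M.~Bridson \cite{AlB}, rely on centralizers and translation lengths.

Our argument uses instead the topological Radon theorem of E.~Bajm\'oczy and I.~B\'ar\'any \cite{BB}, in a chain-level form similar to that of \cite{GPPTW}. We pick $2d+3$ independent random points of a finite set $B$ and span a simplex of polynomial volume on them. Two disjoint faces must meet. Since these faces are independent, the law $\rho_B$ of their meeting point is concentrated on a set of polynomial size. On the other hand, $\rho_B$ is almost invariant whenever $B$ is. Alternating this step with ball growing \cite{Aw} replaces the size of a F\o lner set by a power of its logarithm, at the cost of a bounded factor in $\eps$. A recursion of the same shape occurs in differential privacy \cite{BNSV}.

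The measure $\rho_B$ also yields an inequality for arbitrary product sets. It is a weak analogue of the expansion property which M.~Sapir \cite{Sa} derived from rapid decay. We write $\diam B=\max_{x,y\in B}|x^{-1}y|_\Gamma$.

\begin{thm}\label{thm:product}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. There is $D>0$ such that all nonempty finite sets $A,B\subset\Gamma$ satisfy
$$|AB|\ \ge\ \frac{|A|^{1/(2d+3)}\,|B|}{(2+\diam B)^{D}}.$$
\end{thm}

\section{On polynomial isoperimetric inequalities}

Let $\Gamma$ be of type $F_\infty$, and let $Y$ be the universal cover of a $K(\Gamma,1)$ with finite skeleta. A map from a $j$-sphere or a $j$-ball to $Y^{(j)}$ is \textbf{admissible} if the preimage of the open $j$-cells is a finite disjoint union of open balls, each mapped homeomorphically onto a cell. The number of these balls is the \textbf{volume} of the map. The \textbf{Dehn function} $\delta^{(j)}(\ell)$ is the least $v$ such that every admissible $j$-sphere of volume at most $\ell$ extends to an admissible $(j+1)$-ball of volume at most $v$; see \cite{BBFS}.

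We use condition (C) only through the following theorem of T.~Riley.

\begin{prop}\label{prop:Riley}
Let $\Gamma$ be a finitely generated group all of whose asymptotic cones are $N$-connected. Then $\Gamma$ is of type $F_{N+1}$. Moreover, in the corresponding cocompact $N$-connected complex, every singular combinatorial $j$-sphere with $1\le j\le N$, of volume and diameter at most $\ell$, bounds a singular combinatorial ball whose volume and diameter are bounded by a polynomial in $\ell$.
\end{prop}
\begin{proof}
This is contained in \cite[Th.~D]{Ri}.
\end{proof}

From now on, chains have coefficients in $\F_2$ unless stated otherwise, and $|c|$ is the number of cells occurring in a chain $c$. Let a finitely generated group $\Gamma$ act on a simplicial complex $X$, freely on the vertices. A \textbf{polynomial straightening} of $\Gamma$ in $X$ is a family of equivariant maps $\sigma:\Gamma^{j+1}\to C_j(X)$, $j\ge0$, such that:
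\begin{itemize}
\item[(S1)] $\sigma(x_0)$ is a single vertex;
\item[(S2)] $\partial\sigma(x_0,\dots,x_j)=\sum_{i=0}^j\sigma(x_0,\dots,\widehat{x_i},\dots,x_j)$ for $j\ge1$;
\item[(S3)] for each $j$, the number $|\sigma(x_0,\dots,x_j)|$ is bounded by a polynomial in the diameter of $\{x_0,\dots,x_j\}$.
\end{itemize}
The complex $X$ is not assumed to be locally finite or cocompact.

\begin{lem}\label{lem:straight}
A group $\Gamma$ as in Theorem~\ref{thm:main} has a polynomial straightening in a simplicial complex of dimension at most $d$.
\end{lem}
\begin{proof}
Assume first (D), and let $Y$ be as above, with a base vertex $o$. By induction on $j\le d$ we construct admissible maps $\tau(x_0,\dots,x_j):\Delta^j\to Y^{(j)}$ which are equivariant and compatible with faces. It suffices to define them when $x_0=1$ and then to translate.

Put $\tau(1)=o$, and let $\tau(1,x_1)$ be a shortest edge path from $o$ to $x_1o$. For $j\ge2$, the $j+1$ faces already constructed form an admissible $(j-1)$-sphere. Its volume is bounded by a polynomial in the diameter of the tuple. We let $\tau(1,x_1,\dots,x_j)$ be a filling of least volume, which is again polynomially bounded by (D).

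Under (C) we perform the same induction using Proposition~\ref{prop:Riley} with $N=d$, keeping track of diameters as well as volumes. In both cases, the cellular chains $[\tau(x_0,\dots,x_j)]$ satisfy (S1)--(S3) in degrees at most $d$.

By the Eilenberg--Ganea theorem \cite[Ch.~VIII, Th.~7.1]{Br}, the group $\Gamma$ acts freely on a contractible complex $X$ of dimension at most $d$, which may be taken simplicial. The modules $C_j(Y)$ are free and $X$ is acyclic. Hence there is an equivariant chain map $\varphi:C_*(Y)\to C_*(X)$ sending vertices to vertices. There are finitely many orbits of cells in $Y^{(d)}$, so $|\varphi(c)|\le C|c|$ in degrees at most $d$.

Set $\sigma=\varphi([\tau])$ in these degrees and $\sigma=0$ above. It remains to check (S2) for $j=d+1$. Its right-hand side is then a $d$-cycle in an acyclic complex of dimension at most $d$, and so it vanishes.
\end{proof}

\begin{lem}\label{lem:ncp}
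If $M$ is as in Corollary~\ref{cor:ncp}, then $\pi_1(M)$ has a polynomial straightening in a triangulation of the universal cover $\widetilde M$.
\end{lem}
\begin{proof}
Lift a smooth triangulation of $M$ and fix a vertex $o$. As there are no conjugate points, $\exp_o$ is a diffeomorphism. Consider the contraction
$$h_u(y)=\exp_o\big(u\exp_o^{-1}y\big),\qquad u\in[0,1].$$
Let $t=d(o,y)$. The differential of $h_u$ at $y$ sends $J(t)$ to $J(ut)$, where $J$ runs over the Jacobi fields along $[o,y]$ vanishing at $o$. Its norm is therefore at most $C(1+t)^a$. Moreover $|\partial_uh_u(y)|=t$.

Let $z$ be an integral simplicial cycle of positive degree, with $\ell^1$-norm at most $\ell$ and support in the $\ell$-ball about $o$. Coning by $h$ gives a Lipschitz filling of $z$ in that ball, whose mass is polynomially bounded in $\ell$. By the Federer--Fleming deformation theorem \cite[\S10.3]{E+}, there is a simplicial filling of $z$ whose norm is at most a constant multiple of this mass, and whose support is within bounded distance of the ball.

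The induction in the preceding proof now applies to integral chains, with alternating signs in (S2). We reduce the result modulo $2$.
\end{proof}

\section{Radon points of random simplices: the measure $\rho_B$}

In this section $\Gamma$ is a finitely generated group with a polynomial straightening $\sigma$ in a simplicial complex $X$ of dimension at most $d$. We put $k=2d+3$.

\subsection{On Radon's theorem for chains}

Let $x=(x_1,\dots,x_k)\in\Gamma^k$. For a nonempty $I\subset\{1,\dots,k\}$, let $x_I$ be the corresponding subtuple, listed by increasing index. Let $V(x_I)$ be the set of vertices of the simplices occurring in $\sigma(x_I)$. A \textbf{Radon point} of $x$ is a vertex lying in $V(x_I)\cap V(x_J)$ for some disjoint nonempty $I$ and $J$. The Radon points form a finite set $R(x)$, and $R(gx)=gR(x)$ for all $g\in\Gamma$.

The next lemma is a variant of the homological Radon theorem of \cite{GPPTW}. We include its proof, which is the usual chain-level proof of the Borsuk--Ulam theorem \cite{Wa}.

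\begin{lem}\label{lem:Radon}
Every $x\in\Gamma^k$ has a Radon point.
\end{lem}
\begin{proof}
Let $\widetilde C$ be the augmented chain complex of $X$. Its basis consists of all simplices, including the empty one, which is the boundary of each vertex. We put $\sigma(x_\varnothing)=\varnothing$, so that (S2) holds in degree $0$ as well.

Let $D_m\subset\widetilde C\otimes\widetilde C$ be spanned by the elements $\alpha\otimes\beta$, where $\alpha$ and $\beta$ are disjoint simplices with $m$ vertices in total. The $D_m$ form a complex under $\partial=\partial\otimes1+1\otimes\partial$, and $D_m=0$ for $m>2d+2$. The flip $T$ of the two factors commutes with $\partial$ and acts trivially on $D_0$. For $m\ge1$ it permutes the basis of $D_m$ without fixed points, so that
\begin{equation}\label{eq:free}
\ker(1+T)=\operatorname{im}(1+T)\quad\text{on } D_m\qquad(m\ge1).
\end{equation}

Suppose that $R(x)$ is empty. Then, for $1\le m\le k$, the chain
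$$e_m=\sum_{\substack{I\sqcup J=\{1,\dots,m\}\\ m\in I}}\sigma(x_I)\otimes\sigma(x_J)$$
belongs to $D_m$. We compute $\partial e_m$ with (S2). A term in which an index $i<m$ has been deleted occurs twice, once from $i\in I$ and once from $i\in J$. Deleting $m$ produces every ordered partition of $\{1,\dots,m-1\}$ once. Thus
$$\partial e_m=(1+T)e_{m-1}\quad(m\ge2),\qquad \partial e_1=\varnothing\otimes\varnothing\ne0.$$

We claim that $e_m\in\partial D_{m+1}+(1+T)D_m$ for $1\le m\le k$. This holds for $m=k$, because $D_k=0$. If $m\ge2$ and $e_m=\partial b+(1+T)b'$, then applying $\partial$ gives $(1+T)(e_{m-1}+\partial b')=0$. By \eqref{eq:free}, the claim follows for $m-1$.

In particular $e_1=\partial b+(1+T)b'$ with $b'\in D_1$. Then $\partial e_1=(1+T)\partial b'=0$, a contradiction.
\end{proof}

\subsection{Stability and concentration}

Given a nonempty finite set $B\subset\Gamma$, choose $x$ uniformly in $B^k$, and then a vertex uniformly in $R(x)$. The law of this vertex is the \textbf{Radon distribution} of $B$:
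$$\rho_B(v)=\frac1{|B|^k}\sum_{x\in B^k}\frac{\mathbf 1_{R(x)}(v)}{|R(x)|}.$$
By Lemma~\ref{lem:Radon}, it is a finitely supported probability measure on the vertices of $X$.

\begin{prop}\label{prop:rho}
There is a polynomial $Q$ with nonnegative coefficients such that the following hold for all nonempty finite sets $B\subset B'\subset\Gamma$ and all $g\in\Gamma$:
\begin{itemize}
\item[(i)] $\rho_{gB}=g\rho_B$;
\item[(ii)] $|B|^k\rho_B\le|B'|^k\rho_{B'}$;
\item[(iii)] $\|g\rho_B-\rho_B\|_1\le k\,|gB\mathbin{\triangle}B|/|B|$;
\item[(iv)] $\sum_v\sqrt{\rho_B(v)}\le Q(\diam B)$.
\end{itemize}
\end{prop}
\begin{proof}
Assertions (i) and (ii) can be read from the definition.

\medskip\noindent(iii). The uniform measures on $B$ and $gB$ are at $\ell^1$-distance $|gB\mathbin{\triangle}B|/|B|$. The distance between their $k$-th tensor powers is at most $k$ times as large. The measures $\rho_B$ and $\rho_{gB}$ are the images of these powers under one Markov kernel, and a Markov kernel does not increase $\ell^1$-distances.

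\medskip\noindent(iv). For $I\ne\varnothing$, let $p_I(v)$ be the probability that $v\in V(x_I)$, where $x$ is uniform in $B^k$. If $I$ and $J$ are disjoint, then $x_I$ and $x_J$ are independent. Therefore
$$\rho_B(v)\le\mathbb P\big(v\in R(x)\big)\le\sum_{I\cap J=\varnothing}p_I(v)\,p_J(v)\le\Big(\sum_Ip_I(v)\Big)^2.$$
Taking square roots and summing over $v$, we obtain
$$\sum_v\sqrt{\rho_B(v)}\le\sum_I\mathbb E\,|V(x_I)|\le 2^k(d+1)\max_{I,\;x\in B^k}|\sigma(x_I)|.$$
The right-hand side is polynomially bounded in $\diam B$ by (S3).
\end{proof}

\section{The size of F\o lner sets}

We keep the setting of the previous section, and let $H<\Gamma$ be generated by a finite symmetric set $S$. For a nonzero finitely supported function $f\ge0$ on $H$, put $\eps(f)=\sum_{s\in S}\|sf-f\|_1/\|f\|_1$. The level sets $F_u=\{f>u\}$ satisfy
\begin{equation}\label{eq:coarea}
\|f\|_1=\int_0^\infty|F_u|\,du,\qquad \|sf-f\|_1=\int_0^\infty|sF_u\mathbin{\triangle}F_u|\,du.
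\end{equation}
In particular, some nonempty level set has $\eps(F_u)\le\eps(f)$. Note also that $\eps$ is invariant under right translations.

The first lemma turns a bound on the diameter of a F\o lner set into a bound on its cardinality. The second goes the other way, and is valid in any group.

\begin{lem}\label{lem:compress}
For each nonempty finite $B\subset H$, there is a nonempty $F\subset H$ with
$$\eps(F)\le2k\,\eps(B)\qquad\text{and}\qquad|F|\le4\,Q(\diam B)^2.$$
\end{lem}
\begin{proof}
Write $q=Q(\diam B)$. Since $H$ acts freely on the vertices of $X$, there is an $H$-equivariant map from the vertex set to $H$. Let $f$ be the image of $\rho_B$ under this map. By Proposition~\ref{prop:rho} and the subadditivity of the square root, we have $\eps(f)\le k\,\eps(B)$ and $\sum_h\sqrt{f(h)}\le q$.

Put $u_0=1/(4q^2)$. Then
$$\int_0^{u_0}|F_u|\,du=\sum_h\min\{f(h),u_0\}\le\sqrt{u_0}\sum_h\sqrt{f(h)}\le\frac12,$$
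so that $\int_{u_0}^\infty|F_u|\,du\ge1/2$. By \eqref{eq:coarea}, there is $u\ge u_0$ such that $F_u$ is nonempty and $\eps(F_u)\le2\eps(f)$. Since $f$ is a probability measure, $|F_u|\le1/u_0=4q^2$.
\end{proof}

\begin{lem}\label{lem:cut}
Let $F\subset H$ be nonempty and finite, and let $0<\eta\le1$. There are $r\le2\eta^{-1}\log|F|$ and a nonempty $B\subset B_r$ with $\eps(B)\le\eps(F)+4|S|\eta$.
\end{lem}
\begin{proof}
We partition $F$ into pieces $E_1,E_2,\dots$ as follows. Start with $F_1=F$. If $F_i$ is nonempty, choose $z_i\in F_i$, and let $r_i$ be the least integer $r\ge0$ such that
$$|F_i\cap B_{r+1}z_i|\le(1+\eta)\,|F_i\cap B_rz_i|.$$
Put $E_i=F_i\cap B_{r_i}z_i$ and $F_{i+1}=F_i\setminus E_i$. By minimality $(1+\eta)^{r_i}\le|F|$, whence $r_i\le2\eta^{-1}\log|F|$.

If $y\in E_i$ and $sy$ lies in a later piece, then $sy$ belongs to $(F_i\cap B_{r_i+1}z_i)\setminus E_i$. This set has at most $\eta|E_i|$ elements. As $S$ is symmetric, there are at most $2|S|\eta|F|$ pairs $(s,y)$ such that $y$ and $sy$ lie in different pieces. Using $|sE\mathbin{\triangle}E|=2|sE\setminus E|$, we deduce that
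$$\sum_i|E_i|\,\eps(E_i)\le|F|\,\big(\eps(F)+4|S|\eta\big).$$
Hence $B=E_iz_i^{-1}$ has the required properties for some $i$.
\end{proof}

\begin{prop}\label{prop:tower}
If $H$ is not virtually nilpotent, then there is $t_0>0$ such that $\Fol\big((4k)^jt_0\big)\ge\tow(j)$ for all $j\ge0$.
\end{prop}
\begin{proof}
We may assume that $H$ is amenable, since otherwise $\Fol(t)=\infty$ for large $t$. Write $K=4k$.

Let $t\ge2$, and choose $F$ with $\eps(F)\le1/(Kt)$ and $|F|=\Fol(Kt)$. Apply Lemma~\ref{lem:cut} with $\eta=1/(4|S|Kt)$. We obtain a set $B\subset B_r$ with
$$\eps(B)\le\frac1{2kt}\qquad\text{and}\qquad r\le8|S|Kt\log\Fol(Kt).$$
Its diameter in $\Gamma$ is at most $2r\max_{s\in S}|s|_\Gamma$. By Lemma~\ref{lem:compress}, we have $\Fol(t)\le4\,Q(\diam B)^2$. Consequently there is a constant $D\ge1$ such that
\begin{equation}\label{eq:rec}
\Fol(t)\le\big(t\,(1+\log\Fol(Kt))\big)^D\qquad\text{for all }t\ge2.
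\end{equation}

Put $y(t)=\Fol(t)^{1/(3D)}$. Fix $t_1\ge2$ so large that $u^2\ge1+3Du$ and $e^u\ge Ku$ for all $u\ge t_1$. Suppose that $y(t)\ge t\ge t_1$. Then \eqref{eq:rec} gives
$$1+3D\log y(Kt)\ \ge\ y(t)^3/t\ \ge\ y(t)^2\ \ge\ 1+3D\,y(t).$$
Hence $y(Kt)\ge e^{y(t)}\ge Kt$, and the argument can be repeated with $Kt$ in place of $t$. By induction, $y(K^jt)\ge\tow(j)$ for all $j$.

It therefore suffices to find one $t_0\ge t_1$ with $y(t_0)\ge t_0$. If there is none, then $\Fol$ is polynomially bounded. We recall why this forces polynomial growth, following \cite{CSC}. If $\eps(F)\le1/r$, then $|gF\cap F|\ge|F|/2$ for all $g\in B_r$. Since $\sum_g|gF\cap F|=|F|^2$, it follows that $|B_r|\le2\,\Fol(r)$. By Gromov's theorem \cite{Gro}, the group $H$ would be virtually nilpotent, contrary to the hypothesis.
\end{proof}

The statements of the introduction now follow.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
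Combine Lemma~\ref{lem:straight} with Proposition~\ref{prop:tower}, noting that $4k=8d+12$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:product}}]
By Lemma~\ref{lem:straight}, Proposition~\ref{prop:rho} applies to $\Gamma$. Write $q=Q(\diam B)$. Since $1=\sum_v\rho_B(v)\le q\max_v\sqrt{\rho_B(v)}$, some vertex $v$ has $\rho_B(v)\ge q^{-2}$. For each $a\in A$, assertions (i) and (ii) give
$$|AB|^k\rho_{AB}(av)\ge|B|^k\rho_{aB}(av)\ge q^{-2}|B|^k.$$
The vertices $av$ are pairwise distinct. Summing over $a$ yields $|AB|^k\ge q^{-2}|A|\,|B|^k$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:growth}}]
Choose an integer $m$ such that $(1+|S|)^r<\tow(\log^*r+m)$ for all $r\ge1$. By Theorem~\ref{thm:main}, every nonempty $F\subset B_r$ has fewer than $\Fol(K^{\log^*r+m}t_0)$ elements. Hence
\begin{equation}\label{eq:ball}
\eps(F)\ge\theta_r:=K^{-\log^*r-m}\,t_0^{-1}.
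\end{equation}
Applied to $F=B_j$ with $j<r$, this gives $|B_{j+1}|\ge\big(1+\theta_r/(2|S|)\big)|B_j|$. The growth estimate follows.

Let $\mu$ be the uniform measure on $S\cup\{1\}$, and let $h_j$ be the Shannon entropy of $\mu^{*j}$. By \eqref{eq:coarea} and \eqref{eq:ball}, we have $\eps(\mu^{*j})\ge\theta_r$ for $j<r$. Since $\mu(1)>0$, Pinsker's inequality gives
$$h_{j+1}-h_j=\sum_s\mu(s)\,D_{\mathrm{KL}}\big(s\mu^{*j}\,\big\|\,\mu^{*(j+1)}\big)\ge c_1\,\eps(\mu^{*j})^2,$$
where $c_1>0$ depends only on $|S|$. Thus $h_r\ge c_1r\theta_r^2$.

Finally, choose $\lambda>0$ with $Z=\sum_{g\in H}e^{-\lambda|g|}<\infty$. Gibbs' inequality gives $h_r\le\lambda\,\mathbb E|w_r|+\log Z$, which proves the second estimate.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:amenable}}]
By Theorem~\ref{thm:main}, it suffices to bound the F\o lner function of $H$ by an iterated exponential.

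\medskip\noindent(i). An elementary amenable group of finite cohomological dimension is torsion-free and virtually solvable of finite Hirsch length \cite{Hi,HL}. It therefore has finite Pr\"ufer rank. A finitely generated torsion-free solvable group of finite Pr\"ufer rank has at most exponential F\o lner function \cite{PSC}, and this property passes to finite extensions.

\medskip\noindent(ii). Inversion is an isometry from the word metric of $\Gamma$ to the metric $d'(x,y)=|xy^{-1}|_\Gamma$, and we use the latter. By hypothesis, there are an integer $n$ and an iterated exponential $E$ with the following property. For each $r\ge1$, the group $\Gamma$ is covered by $n+1$ families of sets of $d'$-diameter at most $E(r)$, distinct members of one family being at distance at least $r$.

Normalize the functions $\max\{0,1-3d'(\cdot,U)/r\}$, where $U$ runs over the cover, so as to obtain a partition of unity $(\phi_U)$. At each point at most $n+1$ of these functions are nonzero, and one of them equals $1$. Hence $\sum_U|\phi_U(sy)-\phi_U(y)|\le C_1/r$ for all $s\in S$ and $y\in\Gamma$, with $C_1$ independent of $r$.

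Choose $F\subset H$ with $\eps(F)\le1/r$ and put $f_U=\phi_U\mathbf 1_F$. Then
$$\sum_U\|f_U\|_1=|F|\qquad\text{and}\qquad\sum_U\sum_{s\in S}\|sf_U-f_U\|_1\le C_2|F|/r.$$
So some nonempty level set $B$ of some $f_U$ has $\eps(B)\le C_2/r$, and its $d'$-diameter is at most $E(r)+r$. After a right translation we have $1\in B$, and then $\diam B\le2E(r)+2r$. Lemma~\ref{lem:compress} gives
$$\Fol\big(r/(2kC_2)\big)\le4\,Q\big(2E(r)+2r\big)^2,$$
as required.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:EA}}]
The group is of type $F_\infty$, by hypothesis or by Proposition~\ref{prop:Riley}. An elementary amenable group of type $F_\infty$ has a finite index subgroup $\Gamma$ of finite cohomological dimension \cite{Kr,KMN}. Conditions (D) and (C) pass to finite index subgroups, so Corollary~\ref{cor:amenable}(i) applies with $H=\Gamma$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:ncp}}]
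A closed manifold without conjugate points whose fundamental group has polynomial growth is flat \cite{BI,Le}. We may thus assume that $\pi_1(M)$ is not virtually nilpotent. Lemma~\ref{lem:ncp} and Proposition~\ref{prop:tower} then give the bound on the F\o lner function. The proof of Corollary~\ref{cor:growth} used nothing but this bound.
\end{proof}

\end{document}
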